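\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathbf{GL}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\title{An equivariant Hilbert basis theorem up to integral closure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every equivariant ideal of a finitely generated $\GL$-algebra is integral over a finitely generated one. This includes positive characteristic, where such algebras need not be noetherian.
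\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a polynomial functor, such as $V \mapsto \Sym^d(V)$ or $V \mapsto V^{\otimes d}$. A {\bf $\GL$-ideal} on $Y$ is a family of ideals $I(n)$ in the coordinate rings of the spaces $Y(\bk^n)$ that is compatible with all linear maps $\bk^N \to \bk^n$. It is {\bf finitely generated} if the $I(n)$ are generated in degrees bounded independently of $n$. The basic problem of equivariant commutative algebra is to determine how much of Hilbert's basis theorem holds for these ideals. Here is some of what is known:
\begin{itemize}
\item All $\GL$-ideals are finitely generated when $Y$ has degree one, by a theorem going back to Cohen \cite{cohen1,cohen2}. Nagpal--Sam--Snowden \cite{NSS} proved the same for $\Sym^2$ and $\bigwedge^2$ in characteristic zero.
\item Draisma \cite{draisma} proved, for every $Y$, that radical $\GL$-ideals satisfy the ascending chain condition. This was extended to base rings with noetherian spectrum in \cite{BDD}. Erman--Sam--Snowden \cite{ESS} showed that topological noetherianity of this kind ascends along equivariant maps of finite type.
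\item Ganapathy \cite{gan1,gan2} showed that in every positive characteristic there are $\GL$-ideals that are not finitely generated.
\end{itemize}
In characteristic $p$, then, the basis theorem is false, and the general substitute for it sees only the underlying closed sets. The aim of this paper is to prove a basis theorem that holds in all characteristics and retains infinitesimal information.

Recall that an element $f$ is {\bf integral} over an ideal $J$ if it satisfies an equation $f^r+a_1f^{r-1}+\cdots+a_r=0$ with $a_i \in J^i$. These elements form the integral closure $\overline{J}$. While the radical of $J$ records which points lie on $V(J)$, the integral closure records the order to which each arc meets $V(J)$. A {\bf finitely generated $\GL$-algebra} is a quotient of the coordinate ring of a polynomial functor by a $\GL$-ideal; see \S\ref{s:pol}. Our main result is the following.

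\begin{theorem} \label{thm:main}
Let $B$ be a noetherian ring containing a field, let $A$ be a finitely generated $\GL$-algebra over $B$, and let $I$ be a $\GL$-ideal of $A$. Then there is a finitely generated $\GL$-ideal $J \subset I$ such that $I(n)$ is integral over $J(n)$ for all $n$. In particular, every ascending chain of integrally closed $\GL$-ideals of $A$ stabilizes.
\end{theorem}

There is no restriction on the degree of the functor or on the characteristic. Radical ideals are integrally closed, so over a field the theorem contains Draisma's; the proof does not use his theorem. By Ganapathy's examples, one cannot ask for $J=I$. In terms of equations, we obtain the following:

\begin{corollary} \label{cor:main}
Let $B$ be as above, let $Y$ be a polynomial functor, and let $I$ be a $\GL$-ideal of its coordinate ring $B[Y]$. There is an integer $D$ such that, for every $n$, the ideal $J(n)$ generated by the elements of $I(n)$ of degree at most $D$ has these properties:
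\begin{enumerate}
\item[\rm (a)] $I(n)$ and $J(n)$ have the same integral closure.
\item[\rm (b)] $I(n)$ and $J(n)$ agree locally at every point where $I(n)$ is generated by a regular sequence.
\item[\rm (c)] $\bigl(\sqrt{I(n)}\bigr)^D \subset \overline{J(n)}$.
\end{enumerate}
\end{corollary}

\begin{example}
Work over an algebraically closed field of characteristic $p$. Let $X(n)$ be the variety of tensors of order $d$ and border rank at most $r$ on an $n$-dimensional space, or the closure of the set of forms of degree $d$ and strength at most $r$. Draisma's theorem cuts out $X(n)$ as a set by equations of degree independent of $n$. By Corollary~\ref{cor:main}, such equations can be chosen to define $X(n)$ as a scheme along its entire smooth locus. They can also be chosen to compute, at the singular points as well, every invariant of the ideal that depends only on its integral closure. Examples are the order of contact with arcs, the normalized blow-up, and the test ideals and $F$-pure threshold \cite{BMS}.
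\end{example}

\subsection{Overview of proof}

By the valuative criterion for integral dependence, we must find finitely many elements of $I$ that compute the size of $I$ at every point $y$ of $Y$ over every valuation ring. Choose an irreducible subfunctor $R$ of $Y$ of top degree, and consider balls around $y$ in the direction of $R$. If such a ball has a center that can be computed from a functor smaller than $Y$, then induction provides finitely many elements of $I$ that compute the size of $I$ on the ball. Shrink the ball until these elements are no larger on it than they are at $y$. The key point (Proposition~\ref{prop:newton}) is that the smaller ball again has a center computed from a smaller functor, so we can repeat. A slope of a Newton polygon drops at each repetition, and so the process stops after a bounded number of steps.

The formulas for the centers have denominators. For this reason we run the induction over all finitely generated subalgebras of the coordinate ring. The formulas also involve $p$th roots, and they are not equivariant. This does no harm, because the size of a function on a ball does not depend on the choice of center.

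\subsection{Relation to other work}

Shifting the functor and isolating a top degree coordinate as a coefficient of an equation is the method of \cite{draisma}, which builds on \cite{DES}. Proposition~\ref{prop:newton} is a version of that step with control of errors. Our use of Hasse derivatives on nested balls is modeled on Kaplansky's analysis of pseudo-convergent sequences \cite{kaplansky}. Other uniformity results for arcs in varieties of tensors appear in \cite{BDES}.

We do not treat base rings of mixed characteristic. We also do not decide whether the equivariant spectrum of a finitely generated $\GL$-algebra is noetherian in characteristic $p$. That statement is a theorem of Snowden \cite{snowden} in characteristic zero, and is suggested in characteristic $p$ in \cite{gan1}.

\section{Preliminaries on polynomial functors} \label{s:pol}

Fix a noetherian ring $B$ containing a prime field $\bk$. Let $p$ be the characteristic exponent of $\bk$, so that $p=1$ in characteristic zero.

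A {\bf polynomial functor} $Y$ is a strict polynomial functor over $\bk$ of finite length \cite{FS}. It is a direct sum $Y_0 \oplus \cdots \oplus Y_d$ of homogeneous pieces, and we allow $Y_0 \ne 0$. For a $\bk$-algebra $\Lambda$ put $Y(\Lambda^n)=\Lambda \otimes Y(\bk^n)$. A matrix $\gamma \colon \Lambda^N \to \Lambda^n$ induces a linear map $Y(\Lambda^N) \to Y(\Lambda^n)$, written $y \mapsto \gamma y$, whose entries are polynomials over $\bk$ in the entries of $\gamma$.

Put $B[Y](n)=B \otimes \Sym(Y(\bk^n)^*)$. For $f \in B[Y](n)$ and a generic $n \times N$ matrix $\gamma$, expand
\begin{displaymath}
f(\gamma y)=\sum_{\nu} \gamma^{\nu} f^{\nu}(y), \qquad f^{\nu} \in B[Y](N).
\end{displaymath}
We call the $f^{\nu}$ the {\bf polarizations} of $f$. A {\bf $\GL$-submodule} $M$ of $B[Y]$ is a family of $B$-submodules $M(n) \subset B[Y](n)$ that is closed under polarization. A polarization of a polarization of $f$ is a linear combination of polarizations of $f$. Thus the $\GL$-submodule generated by a set of elements is the span of their polarizations. We say $M$ is {\bf finite} if its elements have bounded degree as polynomials in $y$. Polarization does not raise this degree.

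A $\GL$-ideal is a $\GL$-submodule consisting of ideals, and it is finitely generated if it is generated as an ideal by a finite $\GL$-submodule. A finitely generated $\GL$-algebra over $B$ is a quotient of some $B[Y]$ by a $\GL$-ideal. Nothing is lost by taking $Y$ over the prime field: a finitely generated strict polynomial functor over $B$ is a quotient of a finite sum of tensor products of divided powers, and these are defined over $\bk$.

\begin{proposition} \label{prop:finite}
A $\GL$-submodule is finite if and only if it is generated by finitely many elements. In this case each $M(n)$ is a finitely generated $B$-module.
\end{proposition}

\begin{proof}
Suppose the elements of $M$ have degree at most $e$, and $Y$ has degree $d$. Each $M(n)$ is finitely generated, since $B$ is noetherian. It is spanned by weight vectors for the diagonal torus, of total weight at most $de$. Such a vector $f$ involves at most $de$ of the $n$ basis vectors. So $f(y)=f(\iota \pi y)$ for suitable matrices $\pi \colon \bk^n \to \bk^{de}$ and $\iota \colon \bk^{de} \to \bk^n$. As $f \circ \iota \in M(de)$, we see that $M(de)$ generates $M$. The converse is clear.
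\end{proof}

\begin{proposition} \label{prop:span}
Let $R$ be an irreducible polynomial functor, let $\kappa$ be an infinite field containing $\bk$, and let $\lambda$ be a non-zero linear form on $R(\kappa^m)$. For each $n$, the forms $z \mapsto \lambda(\psi z)$, with $\psi \in \Hom(\kappa^n,\kappa^m)$, span $R(\kappa^n)^*$.
\end{proposition}

\begin{proof}
As $n$ varies, the common kernels of these forms make up a proper subfunctor of $R$ over $\kappa$. Irreducible polynomial functors remain irreducible over every extension field \cite[Chapter~3]{green}, so this subfunctor vanishes.
\end{proof}

Suppose $Y$ has degree $d>0$ and $R \subset Y_d$ is an irreducible subfunctor. Regard $R(V)$ as a subspace of $Y(\bk^m \oplus V)$ through the second summand, and define
\begin{displaymath}
Y^{[m]}(V)=Y(\bk^m \oplus V)/R(V).
\end{displaymath}
This is a polynomial functor of degree at most $d$, and its degree $d$ piece is $Y_d/R$. Projection onto $V$ induces a map $Y^{[m]} \to Y/R$.

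\section{Preliminaries from valuation theory}

By a {\bf valued field} we mean an algebraically closed field $K$, with a valuation $|\cdot|$ written multiplicatively, together with a homomorphism from $B$ to its valuation ring $\cO$. The valuation may have any rank. The value group is divisible and the residue field is infinite. A {\bf radius} is an element of $|K|$; zero is allowed, and we use the convention $0^0=1$. If $W$ is a finite dimensional $\bk$-vector space and $z \in K \otimes W$, then $\Vert z \Vert$ is the largest absolute value of a coordinate of $z$ in a $\bk$-basis of $W$. This does not depend on the basis.

The next two facts are standard; for the second, see \cite[\S 6.8]{HS}.

\begin{proposition}[Gauss's lemma] \label{prop:gauss}
For a polynomial $\sum_{\alpha} h_{\alpha} z^{\alpha}$ over $K$ and a radius $\rho$, the maximum of its absolute value on $\{ \Vert z \Vert \le \rho \}$ is attained, and equals $\max_{\alpha} \rho^{|\alpha|} |h_{\alpha}|$.
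\end{proposition}

\begin{proposition} \label{prop:valcrit}
Let $S$ be a noetherian $B$-algebra and $J \subset S$ an ideal. An element $f \in S$ is integral over $J$ if and only if $f \in J\cO$ for every valued field $K$ and every $B$-algebra homomorphism $S \to \cO$.
\end{proposition}

Let $M$ be a finite $\GL$-submodule of $B[Y]$, and let $y \in Y(K^N)$. We do not require $y$ to have coordinates in $\cO$. Define
\begin{displaymath}
|M|_y=\max \{ |f(y)| : f \in M(N) \}.
\end{displaymath}
The maximum exists because $M(N)$ is a finitely generated $B$-module.

\begin{proposition} \label{prop:size}
Suppose $M$ is generated by a set $\Sigma$. Then $|M|_y$ is the maximum of $|f(\gamma y)|$, taken over all $n$, all $f \in \Sigma \cap M(n)$, and all $\gamma \in \Hom(\cO^N,\cO^n)$.
\end{proposition}

\begin{proof}
The module $M(N)$ is spanned by the polarizations $f^{\nu}$ with $f \in \Sigma$. By Gauss's lemma, $\max_{\nu} |f^{\nu}(y)|=\max_{\gamma} |f(\gamma y)|$.
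\end{proof}

Now suppose $Y$ has degree $d>0$, and fix an irreducible subfunctor $R \subset Y_d$. Choose a basis of each $R(\bk^n)$. The Hasse derivatives of $f \in B[Y](n)$ along $R$ are defined by
\begin{displaymath}
f(y+z)=\sum_{\alpha} z^{\alpha} (D^{\alpha}f)(y), \qquad z \in R(\bk^n).
\end{displaymath}
Let $D^jM$ be the $\GL$-submodule generated by the $D^{\alpha}f$ with $f \in M$ and $|\alpha|=j$. It is finite, it equals $M$ for $j=0$, and it vanishes for large $j$. For a radius $\rho$, put
\begin{equation} \label{eq:ball}
|M|_{y,\rho}=\max_{j \ge 0} \rho^j |D^jM|_y.
\end{equation}
By Propositions~\ref{prop:gauss} and~\ref{prop:size}, this is the maximum of $|f(\gamma y+z)|$ over all $n$, all $f \in M(n)$, all $\gamma \in \Hom(\cO^N,\cO^n)$, and all $z \in R(K^n)$ with $\Vert z \Vert \le \rho$. We think of it as the size of $M$ on the ball of radius $\rho$ around $y$.

\section{Centers of balls}

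Keep $Y$, $d$ and $R$ as above. A {\bf formula of level $e$} on a finite dimensional $K$-vector space is a $K$-linear combination of monomials in the coordinates, with non-negative exponents in $p^{-e}\mathbf{Z}$ and total degree at most $e$. Taking $p$th roots is additive, so composing a formula with a linear map does not raise its level. Sums, products and $p$th roots of formulas are formulas, with level bounded in terms of the original levels.

Let $y \in Y(K^N)$ and $\varphi \in \Hom(\cO^N,\cO^m)$. The {\bf shadow} of $y$ along $\varphi$ is the class $w \in Y^{[m]}(K^N)$ of $(\varphi,1)y \in Y(K^m \oplus K^N)$. For $\gamma \in \Hom(\cO^N,\cO^n)$, the point $\gamma w \in Y^{[m]}(K^n)$ is the class of $(\varphi,\gamma)y$. In particular, a linear form in $\gamma y$ that vanishes on $R(K^n)$ is a linear form in $\gamma w$. If we append coordinates to $\varphi$, the old shadow is the image of the new one under a natural linear map.

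\begin{definition} \label{def:approx}
Let $e \ge 1$. We say $y$ is {\bf $e$-approximable within $\rho$} if it has a shadow $w \in Y^{[e]}(K^N)$ with the following property. For each linear form $\xi$ on $Y(\bk^d)$, there is a formula $g_{\xi}$ of level $e$ on $Y^{[e]}(K^d)$ such that
\begin{displaymath}
|\xi(\gamma y)-g_{\xi}(\gamma w)| \le \rho \qquad \text{for all $\gamma \in \Hom(\cO^N,\cO^d)$.}
\end{displaymath}
\end{definition}

This condition is preserved when $e$ or $\rho$ increases. Taking $g_{\xi}=0$ shows that every $y$ is $1$-approximable within $\Vert y \Vert$.

\begin{proposition} \label{prop:center}
For each $e \ge 1$ there is an integer $b$, and there are maps
\begin{displaymath}
c_n \colon Y^{[e]}(K^n) \times K^b \to Y(K^n) \qquad (n \ge 0),
\end{displaymath}
with the following properties.
\begin{enumerate}
\item[\rm (a)] The $p^e$th powers of the coordinates of $c_n$ are polynomials over $\bk$ that do not depend on $K$ and have degree bounded independently of $n$. For fixed $a \in K^b$, the coordinates of $c_n(-,a)$ are formulas of level $e$.
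\item[\rm (b)] Suppose $y \in Y(K^N)$ is $e$-approximable within $\rho$, with shadow $w$. Then there is $a \in K^b$ such that, for all $n$ and all $\gamma \in \Hom(\cO^N,\cO^n)$,
\begin{displaymath}
\gamma y-c_n(\gamma w,a) \in R(K^n) \quad \text{and} \quad \Vert \gamma y-c_n(\gamma w,a) \Vert \le \rho.
\end{displaymath}
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a basis of $Y(\bk^d)^*$. Let $a \in K^b$ be the list of coefficients of one formula $g_{\xi}$ of level $e$ for each basis element $\xi$, and extend $\xi \mapsto g_{\xi}$ by $\bk$-linearity. Here $b$ depends only on $e$.

For each $n$, choose a basis of the annihilator of $R(\bk^n)$ in $Y(\bk^n)^*$, and complete it to a basis of $Y(\bk^n)^*$ by weight vectors in $Y_d(\bk^n)^*$. We define $c_n(v,a)$ by giving the value of each basis element $\eta$ on it. If $\eta$ annihilates $R(\bk^n)$, the value is $\eta$ applied to the image of $v$ in $(Y/R)(K^n)$. Otherwise $\eta$ has total weight $d$, so $\eta=\xi \circ \pi$ for some $\pi \colon \bk^n \to \bk^d$ and $\xi \in Y(\bk^d)^*$, and the value is $g_{\xi}(\pi v)$.

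Part (a) is clear from the construction. For (b), take the formulas given by Definition~\ref{def:approx}. Basis elements of the first kind vanish on $\gamma y-c_n(\gamma w,a)$. Those of the second kind take the value $\xi(\pi\gamma y)-g_{\xi}(\pi\gamma w)$, whose absolute value is at most $\rho$.
\end{proof}

The next proposition is the heart of the paper. For a finite $\GL$-submodule $M$, a point $y$, and $j \ge 1$, put
\begin{displaymath}
\rho_j(M)=\bigl( |M|_y / |D^jM|_y \bigr)^{1/j},
\end{displaymath}
with $\rho_j(M)=\infty$ if $|D^jM|_y=0$.

\begin{proposition} \label{prop:newton}
Let $M$ be a finite $\GL$-submodule of $B[Y]$ and let $j \ge 1$. There is an integer $e$ such that, for all $K$ and $N$, every $y \in Y(K^N)$ with $\rho_j(M)<\infty$ is $e$-approximable within $\rho_j(M)$.
\end{proposition}

\begin{proof}
We use induction on $j$, for all $M$ at once. In this proof ``bounded'' means bounded independently of $K$, $N$ and $y$. We write $|M|$ for $|M|_y$, and put $\rho=\rho_j(M)$.

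\smallskip
{\it Step 1: reduction to a Frobenius power of a linear form.} Let $r$ be the minimum of $\Vert y \Vert$ and the radii $\rho_i(M)$ and $\rho_{j-i}(D^iM)$ for $0<i<j$. By induction, $y$ is $e_0$-approximable within $r$ for a bounded $e_0$. We may therefore assume $\rho<r$. The definition of $r$ gives
\begin{equation} \label{eq:lower}
r^i|D^iM| \le |M| \qquad (0 \le i<j),
\end{equation}
and also $r^j|D^{j-i}D^iM| \le r^i|D^iM| \le |M|$ for $0<i<j$.

Call a multi-index $\alpha$ with $|\alpha|=j$ {\bf pure} if it has a single non-zero entry and $j$ is a power of $p$. If $\alpha$ is not pure, then $D^{\alpha}$ is a non-zero multiple of $D^{\alpha'}D^{\alpha''}$ for some non-zero $\alpha'$ and $\alpha''$. This is clear if $\alpha$ has two non-zero entries. Otherwise $j$ is not a power of $p$, and it holds because $\binom{j}{i} \ne 0$ in $\bk$ for some $0<i<j$. Consequently, for all $f \in M(n)$ and $\gamma \in \Hom(\cO^N,\cO^n)$,
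\begin{equation} \label{eq:mixed}
r^j|(D^{\alpha}f)(\gamma y)| \le |M| \qquad \text{if $|\alpha|=j$ and $\alpha$ is not pure.}
\end{equation}

By Proposition~\ref{prop:finite}, the module $D^jM$ is generated by finitely many of the $D^{\alpha}f$. By Proposition~\ref{prop:size}, there are thus a bounded $m$, an element $f \in M(m)$, a multi-index $\alpha$ with $|\alpha|=j$, and $\varphi_0 \in \Hom(\cO^N,\cO^m)$ such that $|(D^{\alpha}f)(\varphi_0y)|=|D^jM|$. Since $|M|=\rho^j|D^jM|<r^j|D^jM|$, this $\alpha$ is pure by \eqref{eq:mixed}. Hence $j$ is a power of $p$, and there is a linear form $\lambda$ on $R(K^m)$ with
\begin{equation} \label{eq:lambda}
\lambda(z)^j=\sum_{\alpha \text{ pure}} z^{\alpha}(D^{\alpha}f)(\varphi_0y), \qquad \Vert \lambda \Vert^j=|D^jM|.
\end{equation}

\smallskip
{\it Step 2: approximation of $\lambda$.} Let $w_0$ be the shadow, along $\varphi$ say, that shows $y$ is $e_0$-approximable within $r$. Let $a$ be the parameter given by Proposition~\ref{prop:center}(b). For $\gamma \in \Hom(\cO^N,\cO^m)$ put
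\begin{displaymath}
\zeta_{\gamma}=\gamma y-c_m(\gamma w_0,a) \in R(K^m), \qquad \text{so that } \Vert \zeta_{\gamma} \Vert \le r.
\end{displaymath}
Let $w$ be the shadow of $y$ along $(\varphi,\varphi_0) \colon \cO^N \to \cO^{e_0+m}$. Consider
\begin{displaymath}
x_{\gamma}=(\varphi_0,\gamma)y-\zeta_{\gamma} \in Y(K^m \oplus K^m),
\end{displaymath}
where $\zeta_{\gamma}$ is placed in the second summand. The class of $x_{\gamma}$ in $Y^{[m]}(K^m)$ is a linear function of $\gamma w$. Its image under projection to the second summand is $c_m(\gamma w_0,a)$. The linear map
\begin{displaymath}
Y(K^m \oplus K^m) \to Y^{[m]}(K^m) \oplus Y(K^m)
\end{displaymath}
recording these two items is injective. So the coordinates of $x_{\gamma}$ are given by formulas in $\gamma w$ that have bounded level and do not depend on $\gamma$.

Let $s$ be an indeterminate, and apply the matrix $(1,s) \colon K[s]^m \oplus K[s]^m \to K[s]^m$ to $x_{\gamma}$. Since $R$ is homogeneous of degree $d$, the result is $(\varphi_0+s\gamma)y-s^d\zeta_{\gamma}$. It follows that the coefficient of $s^{jd}$ in
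\begin{equation} \label{eq:taylor}
f\bigl((\varphi_0+s\gamma)y-s^d\zeta_{\gamma}\bigr)=\sum_{\alpha} (-s^d)^{|\alpha|} \, \zeta_{\gamma}^{\alpha} \, (D^{\alpha}f)\bigl((\varphi_0+s\gamma)y\bigr)
\end{equation}
equals $h(\gamma w)$, for a formula $h$ of bounded level that does not depend on $\gamma$.

We now estimate the contribution of each $\alpha$ to this coefficient.
\begin{itemize}
\item If $|\alpha|>j$, there is no contribution.
\item Suppose $|\alpha|=i<j$. The matrix $\varphi_0+s\gamma$ is integral for $s \in \cO$. By Gauss's lemma, every coefficient of the polynomial $(D^{\alpha}f)((\varphi_0+s\gamma)y)$ in $s$ has absolute value at most $|D^iM|$. By \eqref{eq:lower}, the contribution has absolute value at most $|M|$.
\item If $|\alpha|=j$, the contribution is $(-1)^j\zeta_{\gamma}^{\alpha}(D^{\alpha}f)(\varphi_0y)$. If $\alpha$ is not pure, it has absolute value at most $|M|$ by \eqref{eq:mixed}. The pure terms sum to $(-1)^j\lambda(\zeta_{\gamma})^j$.
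\end{itemize}
Using \eqref{eq:lambda}, we conclude that
\begin{displaymath}
|\lambda(\zeta_{\gamma})^j-(-1)^jh(\gamma w)| \le |M|=\rho^j \Vert \lambda \Vert^j.
\end{displaymath}
Let $\lambda_0$ be a scalar multiple of $\lambda$ of norm $1$. As $j$ is a power of $p$, we can take $j$th roots in the last inequality and rescale. This gives a formula $h_1$ of bounded level with $|\lambda_0(\zeta_{\gamma})-h_1(\gamma w)| \le \rho$. Extend $\lambda_0$ to an $\cO$-linear form $\tilde{\lambda}$ on $Y(\cO^m)$. Then $\tilde{\lambda}(\gamma y)=\tilde{\lambda}(c_m(\gamma w_0,a))+\lambda_0(\zeta_{\gamma})$. So there is a formula $h_2$ of bounded level such that
\begin{equation} \label{eq:onelinear}
|\tilde{\lambda}(\gamma y)-h_2(\gamma w)| \le \rho \qquad \text{for all $\gamma \in \Hom(\cO^N,\cO^m)$.}
\end{equation}

\smallskip
{\it Step 3: approximation of all linear forms.} Choose a bounded $e$ that is at least $e_0+m$ and at least the level of $h_2$. After appending zero coordinates to $(\varphi,\varphi_0)$, we may regard $w$ as a shadow in $Y^{[e]}(K^N)$. Let $L$ be the set of $\cO$-linear forms $\xi$ on $Y(\cO^d)$ that admit a formula $g_{\xi}$ as in Definition~\ref{def:approx}, for this $e$, $w$ and $\rho$. It is an $\cO$-module, and it contains the annihilator of $R(\cO^d)$. Applying \eqref{eq:onelinear} to $\psi\gamma$ shows that $L$ contains $\tilde{\lambda} \circ \psi$ for every $\psi \in \Hom(\cO^d,\cO^m)$.

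The reduction of $\lambda_0$ modulo the maximal ideal is non-zero. By Proposition~\ref{prop:span} and Nakayama's lemma, the forms $\lambda_0 \circ \psi$ generate the dual of $R(\cO^d)$. Thus $L$ contains every linear form, as required.
\end{proof}

Only finitely many $D^jM$ are non-zero, so we obtain:

\begin{corollary} \label{cor:newton}
For each finite $\GL$-submodule $M$ there is an integer $e(M)$ with the following property. If $|D^jM|_y \ne 0$ and $|M|_y \le \rho^j|D^jM|_y$ for some $j \ge 1$, then $y$ is $e(M)$-approximable within $\rho$.
\end{corollary}

\section{Proof of main results}

For a finite $\GL$-submodule $C$ of $B[Y]$, let $B\langle C \rangle$ be the family of $B$-subalgebras that it generates. This is again a $\GL$-submodule. We will prove the following assertion for every polynomial functor $Y$.

\begin{quotation}
{\bf Statement $\cP(Y)$.} Let $C$ be a finite $\GL$-submodule of $B[Y]$, and let $I$ be a $\GL$-ideal of $B\langle C \rangle$. Then there is a finite $\GL$-submodule $F \subset I$ with the following property. For all $K$ and $N$, all $y \in Y(K^N)$ with $|C|_y \le 1$, and all finite $\GL$-submodules $M \subset I$, we have $|M|_y \le |F|_y$.
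\end{quotation}

Call a functor $Z$ {\bf smaller} than $Y$ if it has lower degree, or if it has the same degree $d$ and $Z_d$ has smaller length than $Y_d$. This relation is well-founded. The functor $Y^{[e]}$ is smaller than $Y$, and remains so after adding a constant functor.

\begin{lemma} \label{lem:control}
Let $Y$ have positive degree, let $R$ be as above, and assume $\cP(Z)$ for all $Z$ smaller than $Y$. Let $C$ and $I$ be as in $\cP(Y)$, and let $e \ge 1$. There is a finite $\GL$-submodule $F \subset I$ with the following property. If $y$ is $e$-approximable within $\rho$ and $|C|_{y,\rho} \le 1$, then $|M|_{y,\rho} \le |F|_{y,\rho}$ for all finite $\GL$-submodules $M \subset I$.
\end{lemma}

\begin{proof}
Take $b$ and $c_n$ from Proposition~\ref{prop:center}, and put $q=p^e$. Let $Z=Y^{[e]} \oplus \bk^b \oplus \bk$, where the last two summands are constant functors. We write points of $Z$ as $(w,a,t)$. For $f \in B[Y](n)$ and a multi-index $\alpha$, define
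\begin{displaymath}
f_{\alpha}(w,a,t)=\Bigl( t^{|\alpha|} \, (D^{\alpha}f)\bigl(c_n(w,a)\bigr) \Bigr)^q.
\end{displaymath}
By Proposition~\ref{prop:center}(a), this is an element of $B[Z](n)$, and its degree is bounded in terms of the degree of $f$, independently of $n$. For a finite $\GL$-submodule $M$ of $B[Y]$, let $M'$ be the $\GL$-submodule of $B[Z]$ generated by all $f_{\alpha}$ with $f \in M$. Then $M'$ is finite.

The $q$th power map is a ring homomorphism, so the Leibniz rule gives
\begin{displaymath}
(f+g)_{\alpha}=f_{\alpha}+g_{\alpha}, \qquad (fg)_{\alpha}=\sum_{\beta \le \alpha} f_{\beta} \, g_{\alpha-\beta}.
\end{displaymath}
Also $f_{\alpha} \in B$ for $f \in B$. Therefore $M' \subset B\langle C' \rangle$ whenever $M \subset B\langle C \rangle$. Let $I'$ be the $\GL$-ideal of $B\langle C' \rangle$ generated by the $M'$, as $M$ ranges over the finite $\GL$-submodules of $I$. Apply $\cP(Z)$ to $C'$ and $I'$, and let $E \subset I'$ be the resulting finite $\GL$-submodule. By Proposition~\ref{prop:finite}, there is a finite $\GL$-submodule $F \subset I$ such that $E$ lies in the ideal of $B\langle C' \rangle$ generated by $F'$.

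Now let $y \in Y(K^N)$ and $\rho$ be as in the statement. Let $w$ and $a$ be as in Proposition~\ref{prop:center}(b), choose $t \in K$ with $|t|=\rho$, and put $v=(w,a,t) \in Z(K^N)$. For $f \in B[Y](n)$ and $\gamma \in \Hom(\cO^N,\cO^n)$, Gauss's lemma gives
\begin{displaymath}
\max_{\alpha} |f_{\alpha}(\gamma v)|
=\max_{\Vert z \Vert \le \rho} |f(c_n(\gamma w,a)+z)|^q
=\max_{\Vert z \Vert \le \rho} |f(\gamma y+z)|^q,
\end{displaymath}
where $z$ ranges over $R(K^n)$. The second equality holds because the two balls coincide, by Proposition~\ref{prop:center}(b). Proposition~\ref{prop:size} now shows that
\begin{displaymath}
|M'|_v=|M|_{y,\rho}^{\,q}
\end{displaymath}
for every finite $M$. In particular $|C'|_v \le 1$. Hence for finite $M \subset I$ we have $|M'|_v \le |E|_v \le |F'|_v$, which is the desired inequality.
\end{proof}

\begin{lemma} \label{lem:P}
Statement $\cP(Y)$ holds for every polynomial functor $Y$.
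\end{lemma}

\begin{proof}
We use induction on $Y$. If $Y$ has degree zero, nothing depends on $n$, and $B\langle C \rangle$ is a noetherian ring. We can then take $F$ to be the span of finitely many generators of $I$. So suppose $Y$ has degree $d>0$, choose an irreducible $R \subset Y_d$, and assume the statement for all smaller functors. Let $C$ and $I$ be given.

We first construct integers $e_0 \le e_1 \le \cdots$ and finite $\GL$-submodules $F_0 \subset F_1 \subset \cdots$ of $I$. Put $e_0=e(C)$, in the notation of Corollary~\ref{cor:newton}. Given $e_i$, let $F_i$ be the module that Lemma~\ref{lem:control} provides for $e_i$, enlarged to contain the earlier ones. Then put $e_{i+1}=\max(e_i,e(F_i))$. Choose $\mu$ such that $D^jF_0=0$ for $j>\mu$. All of these choices are independent of any point. We claim that $F=F_{\mu}$ has the required property.

Fix $y \in Y(K^N)$ with $|C|_y \le 1$. Let $r_0$ be the largest radius $\rho \le \Vert y \Vert$ with $|C|_{y,\rho} \le 1$. Given $r_i$, let $r_{i+1}$ be the largest radius $\rho \le r_i$ with $|F_i|_{y,\rho}=|F_i|_y$. These exist by \eqref{eq:ball}, since the value group is divisible.

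The point $y$ is $e_i$-approximable within $r_i$ for every $i$. Indeed, either $r_0=\Vert y \Vert$, or $r_0^j|D^jC|_y=1 \ge |C|_y$ for some $j \ge 1$, in which case Corollary~\ref{cor:newton} applies. Similarly, either $r_{i+1}=r_i$, or $r_{i+1}=\rho_j(F_i)$ for some $j \ge 1$, and the corollary applies again. Since $|C|_{y,r_i} \le 1$, the choice of $F_i$ gives
\begin{equation} \label{eq:control}
|M|_{y,r_i} \le |F_i|_{y,r_i} \qquad \text{for all finite $\GL$-submodules $M \subset I$.}
\end{equation}

Let $j_i$ be the least $j \ge 0$ such that $r_i^j|D^jF_i|_y=|F_i|_{y,r_i}$. Then $j_0 \le \mu$. We show that $j_i>0$ implies $j_{i+1}<j_i$. Write $j=j_i$, $r=r_i$ and $r'=r_{i+1}$; note that $r>0$, as $j>0$. For any $l \ge j$, applying \eqref{eq:control} to $F_{i+1}$ gives $r^l|D^lF_{i+1}|_y \le r^j|D^jF_i|_y$. Since $r' \le r$, we obtain
\begin{displaymath}
(r')^l|D^lF_{i+1}|_y \le (r'/r)^l \, r^j|D^jF_i|_y \le (r')^j|D^jF_i|_y \le |F_i|_{y,r'}=|F_i|_y \le |F_{i+1}|_y.
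\end{displaymath}
So in the maximum \eqref{eq:ball} that defines $|F_{i+1}|_{y,r'}$, no term with index $l \ge j$ exceeds the term with index $0$. Thus $j_{i+1}<j$.

It follows that $j_i=0$ for some $i \le \mu$. For this $i$ and any finite $\GL$-submodule $M \subset I$, we get from \eqref{eq:control} that
\begin{displaymath}
|M|_y \le |M|_{y,r_i} \le |F_i|_{y,r_i}=|F_i|_y \le |F_{\mu}|_y. \qedhere
\end{displaymath}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $A$ as a quotient of $B[Y]$. Integral dependence is preserved by ring homomorphisms, so after replacing $I$ with its inverse image we may assume $A=B[Y]$. Let $C$ be the $\GL$-submodule of linear forms, so that $B\langle C \rangle=B[Y]$. Take $F \subset I$ as in $\cP(Y)$, and let $J$ be the ideal it generates.

Let $f \in I(n)$, and let $M$ be the $\GL$-submodule generated by $f$. A $B$-algebra homomorphism $B[Y](n) \to \cO$ is a point $y \in Y(\cO^n)$, and any such point has $|C|_y \le 1$. Hence $|f(y)| \le |M|_y \le |F|_y$, which says that $f \in J(n)\cO$. By Proposition~\ref{prop:valcrit}, $f$ is integral over $J(n)$.

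For the last assertion, apply this to the union $I$ of an ascending chain of integrally closed $\GL$-ideals. The ideal $J$ is contained in some member of the chain, by Proposition~\ref{prop:finite}. That member then contains $I$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Each of the three properties is preserved when $D$ increases. Part (a) is Theorem~\ref{thm:main}.

For (b), localize at the point in question, and let $\fm$ be the maximal ideal. Write $I$ and $J$ for the localized ideals. By (a) we have $I^{r+1}=JI^r$ for some $r$. Since $I$ is generated by a regular sequence, the ring $\bigoplus_{i} I^i/\fm I^i$ is the polynomial ring on $I/\fm I$. The image of $J$ in $I/\fm I$ is a space of linear forms that generates all forms of degree $r+1$, so it is all of $I/\fm I$. Nakayama's lemma gives $J=I$.

For (c), note that the ideals $\sqrt{I(n)}$ form a $\GL$-ideal. Indeed, if a power of $f(\gamma y)$ has all of its $\gamma$-coefficients in $I(N)$, then the $\gamma$-coefficients of $f(\gamma y)$ are nilpotent modulo $I(N)$. Apply $\cP(Y)$ to this $\GL$-ideal, with $C$ the linear forms, to obtain $F$. Let $f_1,\ldots,f_k$ generate $F$. Choose $D$ large enough for (a), and such that $f_i^D \in I$ for all $i$. Let $M \subset I$ be the $\GL$-submodule generated by the $f_i^D$. Proposition~\ref{prop:size} gives $|F|_y^D=|M|_y$. So if $g_1,\ldots,g_D \in \sqrt{I(n)}$ and $y \in Y(\cO^n)$, then $|(g_1 \cdots g_D)(y)| \le |M|_y$. By Proposition~\ref{prop:valcrit}, the product $g_1 \cdots g_D$ lies in $\overline{I(n)}=\overline{J(n)}$.
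\end{proof}

\end{document}
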